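# The Chen–Yang volume conjecture for triangulations of large valence and for random 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $N$ such that the Chen–Yang volume conjecture holds for every compact orientable 3-manifold with an ideal triangulation whose edges all have valence at least $N$. We also allow sparse edges of any valence $\ge3$, and sparse cusps. It follows that a random 3-manifold with boundary satisfies the conjecture with probability tending to 1.

## 1. Introduction

Let $r$ be odd and let $\mathrm{TV}_r$ be the Turaev–Viro invariant at $q=e^{2\pi i/r}$. Chen and Yang [CY] conjectured that every finite-volume hyperbolic 3-manifold, possibly with totally geodesic boundary, satisfies
$$\lim_{r\to\infty}\frac{2\pi}{r}\log|\mathrm{TV}_r(M)|=\mathrm{Vol}(M).\tag{1}$$

**Previous results.** For geodesic boundary, Yang [Y] proved a relative version with small cone angles along the edges of a triangulation, whereas (1) corresponds to cone angle $2\pi$. Meng, Wu and Yang [MWY] recently proved the first cases of (1) with geodesic boundary, and to my knowledge the only ones. These are the compact manifolds having an ideal triangulation with *one edge*.

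The closest results without geodesic boundary concern fundamental shadow links. Their complements satisfy (1) [BDKY]. So do their integral fillings, if the slopes are long enough (Shen [S]) or the total loss of volume is small enough (Meng, Wu, Yang and Yang [MWWY]). Both thresholds depend on the link.

**New results.** Ekanayake, Forester and Miller [EFM] study the Frigerio–Martelli–Petronio manifolds $\mathcal M_{g,k}$ by grouping the two tetrahedra at each cusp into a standard block. All other edges of these blocks lie on an edge of large valence. We use these blocks to treat cusps in the state sum.

Let $\mathcal T$ be an ideal triangulation of a compact connected orientable 3-manifold $M$. A *slot* is an edge of a tetrahedron before gluing, so the valence of an edge is its number of slots. We use two kinds of *block*, each with one *inner* edge.

- A *$k$-bipyramid* consists of $k$ distinct tetrahedra around an edge of valence $k$.
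- A *cusp block* consists of two tetrahedra glued to each other along the three faces at one vertex of each. The vertex link is a torus, and the six slots at that vertex form the inner edge. These are the units of the chains in [EFM].

**Theorem.** There is an absolute constant $N$, and for each $K\ge3$ a constant $N'$, with the following property. Partition $\mathcal T$ into single ("ordinary") tetrahedra, $k$-bipyramids with $3\le k\le K$, and $\mathbf c\ge0$ cusp blocks. Suppose that each non-inner edge $e$ has $n_e$ slots in ordinary tetrahedra and $s_e$ slots in blocks, where
$$n_e\ge N,\qquad n_e\ge N's_e .$$
Then $M$ is hyperbolic with geodesic boundary and $\mathbf c$ cusps. Moreover, for some $C\ne0$,
$$\mathrm{TV}_r(M)=(-1)^{\frac{r+1}2\chi(M)}\,C\,r^{\frac{3\chi(M)+\mathbf c}{2}}\,e^{\frac r{2\pi}\mathrm{Vol}(M)}\,(1+o(1)).$$
In particular, (1) holds.

**Corollary A.** If all valences are at least $N$, then (1) holds for $M$ and for all its finite covers. The Reshetikhin–Turaev invariants of the double satisfy $|\mathrm{RT}_r(DM)|\sim C'e^{r\,\mathrm{Vol}(DM)/4\pi}$ with $C'>0$.

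**Corollary B.** The Petri–Raimbault random manifold [PR], glued from $n$ truncated tetrahedra, satisfies (1) with probability tending to 1 as $n\to\infty$.

**Corollary C.** There is an absolute constant $N''$ such that (1) holds for every $M\in\mathcal M_{g,k}$ with $g\ge N''(k+1)$.

For $k\ge1$, Corollary C appears to give the first examples with both cusps and geodesic boundary.

The hypothesis of the Theorem is local. Let $v_8$ be the volume of the regular ideal octahedron. Neither the number of edges nor the volume loss $|\mathcal T|v_8-\mathrm{Vol}(M)$ is bounded, since both are multiplied by the degree in a cover. We do not compute $N$ or identify $C$ with a torsion, and (1) remains open for general $M$.

**Method.** The largest terms of the state sum cancel because of a reflection symmetry of the $6j$-symbol. This symmetry was proposed by Chen and Murakami [CM]. It was proved up to exponentially small errors in [S, MWWY], and exactly for integer colours in [MWY]. Sections 3 and 4 prove the versions of the one-tetrahedron estimates that we need.

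In a large triangulation, the error made in one tetrahedron, multiplied by the maxima of all the other factors, is far larger than the answer. The main new step, in Section 6, is a Peierls-type expansion that retains the cancellation at every edge away from the errors. The analysis of blocks in Section 5 is also new.

## 2. Preliminaries

Put $\lambda=r/2\pi$, $\varepsilon=(-1)^{(r+1)/2}$, $\kappa=r/2-1$ and $\langle x\rangle=2\sin(x/\lambda)$. A quantity has *exponent* at most $V$ if it is $O(e^{\lambda(V+o(1))})$. We write $X\approx Y$ if $X=Y(1+O(e^{-c\lambda}))$ for some $c>0$. A function is *even* if it is even in each variable separately.

### Special functions

The Lobachevsky function $\Lambda$ extends holomorphically from $(0,\pi)$ to the strip $0<\operatorname{Re}\theta<\pi$. For $\theta=x+iy$, its real part is
$$L(\theta)=\frac12\sum_{n\ge1}\frac{e^{-2n|y|}\sin2nx}{n^2}+|y|\Big(\frac\pi2-x\Big).$$
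This formula defines a continuous function on $\mathbb C$, with $\partial_xL=-\log|2\sin\theta|$. Put
$$g(\theta)=\Lambda(\theta)+\Lambda(\tfrac\pi2-\theta),\qquad h(\theta)=\sum_{n\ge1\text{ odd}}\frac{e^{-2n|y|}\sin2nx}{n^2}.$$
Then
$$L(\theta)+L(\tfrac\pi2-\theta)=h(\theta)+\tfrac\pi2|y|,\qquad L(\tfrac\pi2+\theta)+L(\tfrac\pi2-\theta)=0.\tag{2}$$
We have $h(\theta+\frac\pi2)=-h(\theta)$ and $|\partial_yh|\le\frac\pi2$, and $h$ vanishes for $x\in\frac\pi2\mathbb Z$. For $0<x<\frac\pi2$ we have $\partial_x^2h=\operatorname{Re}(-2/\sin2\theta)<0$. Hence
$$|h(\theta)|\le H(|y|):=h(\tfrac\pi4+iy)=\int_0^{e^{-2|y|}}\frac{\arctan t}{t}\,dt,$$
and $h=H$ only when $x\equiv\frac\pi4 \pmod\pi$. The function $H$ is positive and strictly decreasing, and $4H(0)=v_8=3.66\ldots$

Let $s$ be the double sine function, defined in the strip by
$$\log s(\theta)=\int_0^\infty\Big(\frac{\sinh((\pi-2\theta)t)}{2\sinh(\pi t)\sinh(t/\lambda)}-\frac{\lambda(\pi-2\theta)}{2\pi t}\Big)\frac{dt}t .$$
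Square roots of $s$ are taken with this logarithm. Put $\langle x\rangle!=s((x+\frac12)/\lambda)$.

The following facts are standard [R; MWY, §2.3]. The function $s$ is meromorphic, $1/s$ is holomorphic for $\operatorname{Re}\theta<\pi$, and $1/\langle x\rangle!$ vanishes at negative integers. Also
$$\langle x\rangle!=\langle x\rangle\langle x-1\rangle!,\qquad\langle x\rangle!\,\langle\kappa-x\rangle!=1,\qquad\langle x+\tfrac r2\rangle!=-2\sin(\pi x)\langle x\rangle!.\tag{3}$$
On compact subsets of the strip, $\log s=-\lambda\Lambda+O(1/\lambda)$. For fixed $r$, bounded $\operatorname{Re}\theta$ and $\operatorname{Im}\theta\to+\infty$,
$$\log s(\theta)=-\tfrac{i\lambda}2(\theta-\tfrac\pi2)^2+\mathrm{const}+o(1).\tag{4}$$
Use the recurrence to move into the strip, and compare $\sum\log|2\sin|$ with its integral. This gives, uniformly on compact sets,
$$-\log|s(\theta)|\ \begin{cases}\le\lambda(L(\theta)+o(1))&\text{if }\operatorname{Re}\theta<\pi,\\ =\lambda(L(\theta)+o(1))&\text{if }\operatorname{dist}(\lambda\theta,\frac12\mathbb Z)\ge\frac14.\end{cases}\tag{5}$$
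For integers $0\le n<r$ one has $\log|\langle n\rangle!|=-\lambda\Lambda(n/\lambda)+O(\log r)$ [BDKY, Lemma 3.1].

### The state sum

For colours $a_1,\dots,a_6$, let $T_1,\dots,T_4$ be their half-sums over the faces $123,156,246,345$. Let $Q_1,Q_2,Q_3$ be their half-sums over $1245,1346,2356$, and let $Q_4=r-2$. Consider
$$f=\frac{\big(\prod_{i,j=1}^4\langle Q_j-T_i\rangle!\big)^{1/2}}{\prod_i\langle k-T_i\rangle!\,\prod_j\langle Q_j-k\rangle!}.$$
We use the coordinates $z_j=(a_j+1)/\lambda-\pi$ and $\theta=(k+\frac74)/\lambda-\frac{3\pi}2$. The colours $0,2,\dots,r-3$ correspond to a set $\mathcal X\subset(-\pi,\pi)$.

For admissible $x\in\mathcal X^6$ put $J(x)=\sum_{k=\max T_i}^{\min Q_j}f$, and otherwise put $J(x)=0$. Each face accounts for four of the sixteen factors under the root. The root is taken face by face, and is positive when possible.

Restricting the state sum to even colours divides it by $2^{b}$, where $b=\dim H_2(M;\mathbb F_2)$ ([DKY, Theorem 2.9], [Y, §4]). In the definition of the $6j$-symbol, substitute
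$$(-1)^k[k+1]!\,[r-2-k]!=\varepsilon r\langle1\rangle^{1-r}.$$
The signs $i^{-\sum a_j}$ of the tetrahedra cancel the signs $(-1)^{T_i}$ of the faces, because each edge occurs equally often in tetrahedra and in faces. Also $[a+1]=-2\sin x/\langle1\rangle$. So, with $\mathbf t$ tetrahedra and $\mathbf e$ edges,
$$\mathrm{TV}_r(M)=2^b\Big(\frac{\varepsilon\langle1\rangle}r\Big)^{\mathbf t}\Big(\frac{-2}{\langle1\rangle}\Big)^{\mathbf e}Z,\qquad Z=\sum_{x\in\mathcal X^{\mathbf e}}\prod_e\sin x_e\prod_\Delta J(x_\Delta).\tag{6}$$

Let $\tau_i,\eta_j$ be the corresponding half-sums of the $z$'s, with $\eta_4=0$. Then
$$f(z,\theta)=\frac{\prod_{i,j}s(\frac\pi2+\eta_j-\tau_i)^{1/2}}{\prod_is(\theta-\tau_i+\frac1{4\lambda})\prod_js(\frac\pi2+\eta_j-\theta+\frac1{4\lambda})}.$$
Where all arguments lie in the strip, $f=e^{\lambda U}(a+o(1))$ with $a$ holomorphic and nowhere zero, and
$$U(z,\theta)=\sum_i\Lambda(\theta-\tau_i)+\sum_j\Lambda(\tfrac\pi2+\eta_j-\theta)-\frac12\sum_{i,j}\Lambda(\tfrac\pi2+\eta_j-\tau_i).$$
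Elsewhere, $\operatorname{Re}U$ denotes the same expression with $L$ in place of $\Lambda$. Let $P\subset\mathbb R^6$ be the open polytope where $|x_i|+|x_j|+|x_k|<\pi$ for each face $ijk$.

We quote the following result from [BY, Theorem 3.5] and [Y, Lemma 3.2 and Theorem 3.9]. The potential used there is $2\pi^2+2iU$.

**Covolume formula.** Suppose a truncated hyperideal tetrahedron has edge lengths $l_j$ and dihedral angles $\alpha_j$. Then $U(il,\cdot)$ has at most one critical point with $0<\operatorname{Re}\theta<\frac\pi2$, and the critical value is $\mathrm{Cov}(l)=\mathrm{Vol}+\frac12\sum\alpha_jl_j$. Moreover $\partial\,\mathrm{Cov}/\partial l_j=\alpha_j/2$.

Positive numbers $l_j$ are such edge lengths when the vertex Gram matrix, with diagonal entries $1$ and other entries $-\cosh l_j$, has negative determinant. At $(l_1,0,\dots,0)$ this determinant is $-8(1+\cosh l_1)$. So all positive $l$ near such a point qualify.

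### Sums and integrals

Let $\Gamma^\pm$ run from $-\frac12$ to $n+\frac12$, above and below the real axis. For holomorphic $\phi$, the residue theorem gives
$$\sum_{m=0}^n\phi(m)=\Big(\int_{\Gamma^+}-\int_{\Gamma^-}\Big)\frac{\phi(m)\,dm}{1-e^{2\pi im}}.\tag{7}$$
Away from $\mathbb Z$, the kernel is $1+O(e^{-2\pi|\operatorname{Im}m|})$ on $\Gamma^+$ and $O(e^{-2\pi|\operatorname{Im}m|})$ on $\Gamma^-$.

The zeros of $\cos\pi\lambda z$ in $(-\pi,\pi)$ form the set $\mathcal X\sqcup-\mathcal X$, and $1/\cos\pi\lambda z$ has residue $2\varepsilon/r$ at each point of $\mathcal X$. Let $\phi$ be *even* and holomorphic on a rectangle $\mathcal R$ centred at $0$, of half-width less than $\pi$. Then
$$\sum_{x\in\mathcal X\cap\mathcal R}\phi(x)\sin x=\frac{i\varepsilon\lambda}2\int_{\partial^+\mathcal R}\frac{\phi(z)\sin z}{\cos\pi\lambda z}\,dz.\tag{8}$$
Here $\partial^+\mathcal R$ is the upper half of the boundary, traversed from left to right. We keep the vertical sides at distance at least $1/4\lambda$ from the poles, moving them by $O(1/\lambda)$ if necessary. The kernel then has exponent $-\pi\operatorname{Im}z$.

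**Laplace's method.** Let $\Gamma$ be a product of $d$ segments. Let $f_r=e^{\lambda U}(a+o(1))$ be holomorphic in $(u,w)$ near $\Gamma\times\{w_0\}$, with $a$ nowhere zero. Suppose $\operatorname{Re}U(\cdot,w_0)$ has a unique maximum on $\Gamma$, which is interior, nondegenerate, and a critical point of $U(\cdot,w_0)$. Then, uniformly for $w$ near $w_0$,
$$\int_\Gamma f_r\,du=\lambda^{-d/2}e^{\lambda\Psi(w)}(A(w)+o(1)).$$
Here $\Psi(w)$ is the nearby critical value, and $A$ is holomorphic and nowhere zero. Moving $\Gamma$ slightly preserves the integral up to $\approx$.

## 3. One tetrahedron

Suppose that $\operatorname{Re}z\in P$ and that $n=Q_3-T_3$ is a nonnegative integer. The second condition does not involve $z_1$. Define
$$E(z)=\sum_{m=0}^nf\big|_{k=T_3+m}.$$
On $\mathcal X^6\cap P$ we have $E=J$, since the additional terms vanish. The next lemma is a version of [MWY, Theorem 3.1] for complex colours.

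**Lemma 1.** $E$ is even in $z_1$.

*Proof.* Put $(x)_m=\langle x\rangle\cdots\langle x+m-1\rangle$, and let $\alpha=T_3+2$, $\beta_j=T_3-Q_j$ and $\gamma_i=T_3-T_i+1$. Then $E$ is its first term multiplied by
$$\varphi=\sum_{m=0}^n\frac{(-n)_m(\alpha)_m(\beta_1)_m(\beta_2)_m}{(1)_m(\gamma_4)_m(\gamma_1)_m(\gamma_2)_m}.$$
This series is balanced: $\gamma_1+\gamma_2+\gamma_4=\alpha+\beta_1+\beta_2+1-n$. Sears' transformation [GR, (III.15)] gives
$$(\gamma_1)_n(\gamma_2)_n\,\varphi=(\gamma_1-\alpha)_n(\gamma_2-\alpha)_n\,\tilde\varphi .$$
In $\tilde\varphi$, for $j=1,2$, the parameter $\beta_j$ is replaced by $\gamma_4-\beta_j$, and $\gamma_j$ by $1+\alpha-n-\gamma_j$.

Let a prime denote the effect of $z_1\mapsto-z_1$. This adds $\kappa-a_1$ to each of $T_1,T_2,Q_1,Q_2$. Since $a_1=Q_1+Q_2-T_3-T_4=T_1+T_2-Q_3$, we get
$$\gamma_4-\beta_1=\beta_2'+\tfrac r2,\qquad1+\alpha-n-\gamma_1=\gamma_2'+\tfrac r2,$$
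and likewise with $1$ and $2$ exchanged. As $\langle x+\frac r2\rangle=-\langle x\rangle$, Sears' identity says exactly that $(\gamma_1)_n(\gamma_2)_n\varphi$ is even in $z_1$.

Up to factors independent of $z_1$, we have $E=(\gamma_1)_n(\gamma_2)_n\varphi\cdot(X_4/X_3)^{1/2}$, where
$$X_j=\langle Q_j-T_1\rangle!\,\langle Q_j-T_2\rangle!\,\langle Q_1-T_j\rangle!\,\langle Q_2-T_j\rangle!.$$
The arguments of $X_3'$ are $\kappa$ minus those of $X_4$. So $\log X_3'=-\log X_4$ and $\log X_4'=-\log X_3$, and the last factor is also even. ∎

**Lemma 2.** Let $\Omega\subset\mathbb C^d$ be a convex domain invariant under $\sigma:z_1\mapsto-z_1$, with $0\in\Omega$. Let $G_r=\lambda^{1/2}e^{\lambda\Phi}(A+o(1))$ be holomorphic on $\Omega$, with $A$ nowhere zero. Let $t$ be a nonzero real linear form in $z_2,\dots,z_d$.

Suppose that near $0$ we have $G_r\circ\sigma\approx G_r$, uniformly on the hyperplanes $t\in t_r+\mathbb Z/\lambda$, where $t_r\in\mathbb R$. Then $\Phi\circ\sigma=\Phi$, and $G_r\circ\sigma\approx G_r$ on every compact subset of $\Omega$.

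*Proof.* Letting $r\to\infty$ shows that $\operatorname{Re}(\Phi\circ\sigma-\Phi)=0$ near $0$ wherever $t$ is real. So $\Phi\circ\sigma-\Phi$ is constant on each such complex hyperplane. It vanishes where $z_1=0$, and hence vanishes identically. Therefore $u_r=G_r\circ\sigma/G_r-1$ is locally uniformly bounded.

Take $t$ as a coordinate, ranging over a small disc $|t|\le R$, and fix the other coordinates near $0$. Interpolate $u_r$ at $m=\lfloor b\lambda\rfloor$ consecutive nodes in $[-b,b]$. At these nodes $u_r=O(e^{-c\lambda})$. For $|t|\le b$, Lagrange's formula bounds the interpolating polynomial by
$$O\Big(e^{-c\lambda}\frac{(4b\lambda)^{m-1}}{(m-1)!}\Big)=O(e^{(4b-c)\lambda}).$$
Hermite's integral formula bounds the remainder by $O((2b/(R-b))^m)$.

For small $b$, then, $u_r$ is exponentially small on an open set. The three-circles theorem, applied along chains of balls, extends this to every compact set. ∎

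**Proposition 3.** On a neighbourhood $\Omega$ of $\{(iy,0,\dots,0):|y|\le3\}$ there are even holomorphic functions
$$F_r=\lambda^{1/2}e^{\lambda\Phi}(A+o(1)),$$
with $\Phi$ even and $A$ nowhere zero, such that:

(a) $E\approx F_r$ near each point $(iy,0,\dots,0)$ with $0\le y\le3$, wherever $E$ is defined;

(b) $\Phi(\zeta,0,\dots,0)=4g(\frac\pi4+\frac\zeta4)$, and $\Phi(z)=v_8-\frac14\sum z_j^2+O(|z|^4)$;

(c) $\Phi(il)=\mathrm{Cov}(l)$ for positive $l$ with $il\in\Omega$.

*Proof.* On the axis $z=(\zeta,0,\dots,0)$, with $\zeta=x+iy$, we have $U=2g(\theta)+2g(\theta-\zeta/2)$. Put
$$G_r(z)=\lambda\int_{\pi/8}^{3\pi/8}f(z,u+z_1/4)\,du.$$
The point $u=\frac\pi4$ is critical, by symmetry. For $\zeta=iy$ the real part of the phase is $\frac\pi2|y|+4h(u+iy/4)$. So Laplace's method gives $G_r=\lambda^{1/2}e^{\lambda\Phi}(A+o(1))$ on a convex $\Omega$ invariant under sign changes. It also gives the first formula in (b). The covolume formula gives (c).

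Next we compare $E$ with $G_r$. Let $\Gamma_b$ be the polygonal path $0\to ib\to\frac\pi2+ib\to\frac\pi2$. For $|x|<\pi$ and $0\le y\le3$, apply (7) in the variable $\theta$, with the paths $\Gamma_{y/4}$ and $\Gamma_{-1}$. For small $w=(z_2,\dots,z_6)$, the paths must be displaced by $O(|w|+1/\lambda)$ to have the correct endpoints and avoid the poles. By the continuity of $L$, all exponents change by an amount that tends to $0$ with $w$.

By (2) and (5), on both paths the integrand, including the kernel, has exponent at most
$$\tfrac\pi2y+\mu(\theta,\zeta),\qquad\mu(\theta,\zeta)=2h(\theta)+2h(\theta-\zeta/2).\tag{9}$$
On the vertical sides $\mu\le2H(y/4)$, and on the bottom $\mu\le4H(1)$. If $x=\pm\pi$, then $\mu$ vanishes on the top and on the vertical sides. So for $|x|\le\pi$, on the two paths,
$$\begin{aligned}&\mu<4H(y/4)\quad\text{except when }x=0,\ \theta=\tfrac\pi4+\tfrac{iy}4;\\ &\mu\le4H(1)\quad\text{when }x=\pm\pi.\end{aligned}\tag{10}$$
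For $y>0$, the first line shows that $E\approx G_r$ near $(iy,0,\dots,0)$.

Near $z=0$, use $\Gamma_1$ and $\Gamma_{-1}$ instead. The $O$-terms of the kernel contribute exponent at most $4H(1)<v_8$. The remaining integral $\lambda\int_{\Gamma_1}f\,d\theta$ deforms to $[0,\frac\pi2]$, where the exponent is $4h(\theta)$. So again $E\approx G_r$.

Now apply Lemmas 1 and 2 with $t=\eta_3-\tau_3$. Near $0$, $G_r$ is invariant up to $\approx$ under the symmetries of the tetrahedron, so Lemma 2 applies to each of the six variables. Let $F_r$ be the average of $G_r$ over all sign changes, and shrink $\Omega$. This proves (a).

Finally, $\partial_1^2\Phi=-1/(2\cos(\zeta/2))$ on the axis. Evenness and symmetry give the expansion in (b). ∎

## 4. A gap away from the centre

For real $x$ and $\theta$, put $p_i=\theta-\tau_i$ and $q_j=\frac\pi2+\eta_j-\theta$. These eight numbers sum to $2\pi$. Let $V(x)$ be the maximum of $\operatorname{Re}U(x,\theta)$ subject to $p_i,q_j\ge0$. By the estimate for integer factorials, $J(x)$ has exponent at most $V(x)$, uniformly in $x$.

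The next lemma is a strict form of the bound in [BDKY], whose argument we follow. Compare also [MWWY, §2.5].

**Lemma 4.** For each $\rho>0$ there is $\delta>0$ such that $J(x)$ has exponent at most $v_8-\delta$ when $\max|x_j|\ge\rho$.

*Proof.* By compactness, it suffices to show that $V(x)<v_8$ for $x\ne0$. Write $\operatorname{Re}U=\Sigma+\sum_\phi\nu_\phi$. Here $\Sigma=\sum\Lambda(p_i)+\sum\Lambda(q_j)$, and $\nu_\phi$ collects the four terms of the face $\phi$. For each face there is a pairing of the $p$'s with the $q$'s such that
$$\Sigma+2\nu_\phi=\sum_{\text{pairs}}\psi(p,q),\qquad\psi(p,q)=\Lambda(p)+\Lambda(q)-\Lambda(p+q).$$

Reduce $p$ and $q$ modulo $\pi$ into $[0,\pi)$. If $p+q=y<\pi$, concavity gives $0\le\psi\le2\Lambda(\frac{\pi-y}2)$, with equality on the right only for $p=q$. If $p+q\ge\pi$, then $\psi(p,q)=-\psi(\pi-p,\pi-q)\le0$, and we set $y=0$.

The four numbers $y$ sum to at most $2\pi$. The function $2\Lambda(\frac{\pi-y}2)$ is strictly concave on $[0,\pi]$ and increasing on $[0,\frac\pi2]$. Hence $\Sigma+2\nu_\phi\le8\Lambda(\frac\pi4)=v_8$. Equality forces all $p_i=q_j=\frac\pi4$, and so $x=0$. Averaging over two faces proves the claim whenever at most two of the $\nu_\phi$ are positive.

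By [BDKY, Lemma 3.4], $\nu_\phi\le0$ if the three coordinates of $\phi$ are nonpositive. Since $\nu_\phi$ is invariant under changing two signs, it is nonpositive whenever the product of these coordinates is nonpositive. Thus, if three of the $\nu_\phi$ are positive, then all four products are positive. Admissibility then gives $x\in\overline P$.

For $x\in P$, the function $U(x,\cdot)$ has negative second derivative and an interior maximum. So $V$ is real analytic on $P$, and it is continuous on $\overline P$. It equals $\Phi$ near $0$, so it is even on $\overline P$. Changing the sign of $x_1$ now returns us to the previous case. ∎

## 5. Blocks

A *piece* is an ordinary tetrahedron or a block. Its weight $W_p$ is its factor in $Z$, summed over the colour of the inner edge if there is one. The weights of a tetrahedron, a bipyramid and a cusp block are
$$J(w),\qquad\sum_{x\in\mathcal X}\sin x\prod_{j=1}^kJ(x,w^{j}),\qquad\sum_{x\in\mathcal X}\sin x\,J(w_1,w_2,w_3,x,x,x)^2.$$
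We regard them as functions of $6$, $5k$ and $3$ variables respectively. Put $\Theta_p=\lambda^{1/2}$, $\varepsilon\lambda^{(k+1)/2}$ and $\varepsilon\lambda^2$ in the three cases.

**Proposition 5.** For each type of piece there are even holomorphic functions
$$F_p=\Theta_p\,e^{\lambda\Phi_p}(A_p+o(1))$$
on a fixed neighbourhood of $0$, with $\Phi_p$ even and $A_p$ nowhere zero, such that the following hold.

(i) At points near $0$ with coordinates in $\mathcal X$, the difference $W_p-F_p$ has exponent at most $\Phi_p(0)-\delta_p$, for some $\delta_p>0$.

(ii) For small positive $l$, the tetrahedra of the piece have hyperbolic shapes with non-inner edge lengths $l$. The total angle at the inner edge is $2\pi$, and the cusp, if present, is complete. If $\alpha_j$ is the total angle belonging to the $j$th variable, then
$$\Phi_p(il)=\mathrm{Vol}+\tfrac12\sum\alpha_jl_j,\qquad\partial\Phi_p(il)/\partial l_j=\alpha_j/2.$$

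For an ordinary tetrahedron this is Proposition 3. Note that (ii) and analyticity make $\Phi_p$ real on imaginary vectors.

### Proof for a bipyramid

By Proposition 3(b),
$$\Phi(iy,0,\dots,0)=\tfrac\pi2y+4H(y/4)\qquad(y\ge0),$$
with derivative $\arctan\sinh(y/2)$. Define $y_k$ by $\sinh(y_k/2)=\tan(\pi/k)$. Since $k\ge3$, we have $0<y_k<3$. The point $iy_k$ is critical for $k\Phi(\zeta,0,\dots,0)+i\pi\zeta$. The second derivative there is negative, and the critical value is
$$V_k=(\tfrac k2-1)\pi y_k+4kH(y_k/4)>0.$$

Choose $x_0<\pi$ close to $\pi$, and then take $w$ small. For real $\theta$ we have $\mu(\theta,\pm\pi)=0$. So the terms of $W_p$ with $|x|>x_0$ have exponent as close to $0$ as we wish.

To the other terms apply (8), on the rectangle $|\operatorname{Re}\zeta|\le x_0$, $|\operatorname{Im}\zeta|\le y_k$. We take $\phi(\zeta)=\prod_jE(\zeta,w^j)$, which is exactly even by Lemma 1. By (9), the integrand at $\zeta=x+iy$ has exponent at most
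$$(\tfrac k2-1)\pi y+k\max_\theta\mu(\theta,\zeta),$$
up to an error that tends to $0$ with $w$. The maximum is taken over the two paths used in (9).

By (10) and the inequality $H(1)<H(y_k/4)$, this exponent is less than $V_k$ on the vertical sides. It is also less than $V_k$ on the top, except at $iy_k$. Near $iy_k$ we use Proposition 3(a). Thus (i) holds with
$$F_p(w)=i\varepsilon\lambda\int_{iy_k-b}^{iy_k+b}e^{i\pi\lambda\zeta}\sin\zeta\prod_jF_r(\zeta,w^j)\,d\zeta$$
for a small fixed $b>0$.

This function is even. By Laplace's method it has the required form, where $\Phi_p(w)$ is the critical value of $\sum_j\Phi(\zeta,w^j)+i\pi\zeta$.

For $w=il$, the real implicit function theorem shows that the critical point is $iy$, where $y$ is critical for $\sum_j\mathrm{Cov}(y,l^j)-\pi y$. This says that the inner angles sum to $2\pi$. Part (ii) now follows from the covolume formula. ∎

### Proof for a cusp block

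Here the saddle point of the inner edge lies at infinity. Put $z=(w_1,w_2,w_3,\zeta,\zeta,\zeta)$, $\omega=\frac12\sum w_j$ and $\theta=\zeta+\frac\omega2+\frac\pi2-u$.

Now $n=a_3/2$, and the values of $u$ occurring in $E$ do not depend on $\zeta$. For small $w$ they lie near $[0,\frac\pi2]$. At $w=0$ we have $U=3g(u)+g(u-\zeta)$.

*Step 1: the limit at infinity.* By (3) and (4),
$$s(a+\xi)s(a-\xi)\sim e^{-2i\lambda\xi(a-\pi/2)}\qquad(\operatorname{Im}\xi\to+\infty).$$
Hence, as $\zeta\to i\infty$, the function $e^{i(\pi\lambda-1)\zeta/2}f$ tends to
$$f^\infty=\frac{\big(s(\frac\pi2-\omega)\prod_js(\frac\pi2+\omega-w_j)\big)^{1/2}\prod_js(\frac{\pi+w_j}2)\;e^{i(u-\frac\pi4)(\lambda(\frac\pi2+\omega)-\frac12)}}{\prod_js(u+\frac{\omega-w_j}2+\frac1{4\lambda})\,s(\frac\pi2-u+\frac{\omega-w_j}2+\frac1{4\lambda})}.$$
Let $E^\infty(w)$ be the corresponding limit of $E$. It is even in $w_1$ by Lemma 1.

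At $w=0$, the phase of $f^\infty$ is $U^\infty=3g(u)+\frac{i\pi}2(u-\frac\pi4)$. It has a critical point at $\frac\pi4+ib$, where $e^{2b}=\sqrt3$. The critical value is $V_\infty=3H(b)+\pi b$. Since $H(b)>3^{-1/2}-3^{-7/2}$, we have $V_\infty>2.5$.

Apply (7) in the variable $u$, with the paths $\Gamma_b$ and $\Gamma_{-1}$. The exponent is at most $3h(u)+\pi\operatorname{Im}u$ on the first path and at most $3h(u)$ on the second. Both are less than $V_\infty$ away from the critical point. So, near $w=0$,
$$E^\infty\approx\lambda\int_{\pi/8+ib}^{3\pi/8+ib}f^\infty\,du.$$
The right side is symmetric in $w_1,w_2,w_3$. Apply Laplace's method, then Lemma 2 with $t=w_3/2$, and average over signs. We obtain an even function
$$F^\infty=\lambda^{1/2}e^{\lambda\Phi^\infty}(A^\infty+o(1))$$
with $A^\infty$ nowhere zero, $E^\infty\approx F^\infty$ and $\Phi^\infty(0)=V_\infty$.

*Step 2: periodicity.* Let $w\in\mathcal X^3$ be small. The substitution $(\zeta,u)\mapsto(-\zeta,\frac\pi2-u)$ permutes the nonzero terms of $E$. So $E$ is even in $\zeta$.

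The factorials that involve $\zeta$ occur in pairs. For an integer $D\ge0$, (3) gives
$$\langle x\rangle!\,\langle D-x\rangle!=\frac{\langle x\rangle\langle x-1\rangle\cdots\langle x-D\rangle}{2\sin\pi(x-D)}.$$
In our pairs the denominator is $\pm2\cos\pi\lambda\zeta$. There are three pairs under the square root, each with $D=r-2-a_j$ odd. There is one pair in the denominator of each term, with $D=r-2-T_1$.

Therefore $E^2\cos\pi\lambda\zeta$ is a $\pi$-periodic rational function of $e^{i\zeta}$. Since $r$ is odd, so is
$$R(\zeta)=\frac{E^2\sin\zeta}{\sin\pi\lambda\zeta}=\frac{2\sin\zeta}{\sin r\zeta}\,E^2\cos\pi\lambda\zeta.$$
Its poles satisfy $\lambda\zeta\in\frac12\mathbb Z$, and $R(i\infty)=(E^\infty)^2$.

*Step 3: the sum.* The integrand in (8) for $\phi=E^2$ is $R\tan\pi\lambda\zeta$. Use the rectangle $|\operatorname{Re}\zeta|\le\frac\pi2$, $|\operatorname{Im}\zeta|\le1$. Its vertical sides are at distance $1/4\lambda$ from the possible poles.

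On the upper boundary, $\tan\pi\lambda\zeta=i+O(e^{-2\pi\lambda y})$, where $y=\operatorname{Im}\zeta$. By periodicity, the integral of $R$ along this boundary is $\pi R(i\infty)$. So the constant $i$ contributes $-\frac{\varepsilon r}4(E^\infty)^2$.

By (2) and (5), wherever $\operatorname{dist}(\lambda\zeta,\frac12\mathbb Z)\ge\frac14$, the exponent of $R$ is at most
$$2\max_{0\le u\le\pi/2}\big(3h(u)+h(u-\zeta)\big),$$
up to an error that tends to $0$ with $w$. Fix $x_0<\frac\pi2$ close to $\frac\pi2$, and then take $w$ small. Up to arbitrarily small changes of exponent, the remaining contributions are bounded as follows.

- On the top, the $O$-term has exponent at most $2v_8-2\pi<v_8$.
- On the sides, $h(u-\zeta)=-h(u+iy)\le-h(u)+\frac\pi2y$. So the $O$-term has exponent at most $v_8-\pi y$.
- The function $E$ is holomorphic for $|\operatorname{Re}\zeta|\le x_0$, so the residues there give the terms of $W_p$ with $|x|\le x_0$. The other residues have exponent at most $4\max h=v_8$, by Cauchy's estimate on circles of radius $1/4\lambda$.
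- Admissibility forces $|x|\le\frac\pi2+O(|w|+1/\lambda)$. So the terms of $W_p$ with $|x|>x_0$ have exponent at most $2V(0,0,0,\frac\pi2,\frac\pi2,\frac\pi2)$ or $2V(0,0,0,-\frac\pi2,-\frac\pi2,-\frac\pi2)$. Both are at most $4\max h=v_8$.

Since $2V_\infty>5>v_8$, part (i) holds with $F_p=-\frac{\varepsilon r}4(F^\infty)^2$ and $\Phi_p=2\Phi^\infty$.

*Step 4: geometry.* Consider edge lengths $(l_1,l_2,l_3,Y,Y,Y)$ with $Y\to\infty$. In the vertex Gram matrix, divide the row and column of the distant vertex by $\cosh Y$. The limit matrix has determinant $-12$ at $l=0$. So for small positive $l$ and large $Y$ these tetrahedra exist, and they converge to a tetrahedron $\Delta^\infty$ with one ideal vertex.

The null vector of that vertex has product $-1$ with the other three vertex vectors. Hence each side face, together with its horocycles, is symmetric and is determined by its base length $l_j$. Two copies of $\Delta^\infty$ therefore glue with matching horospheres. This gives a complete cusp, and the inner angle is $\pi+\pi$.

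For $\zeta=iY$, the function $U-\frac\pi2Y$ converges to $U^\infty$ near the critical point, uniformly for small complex $w$. By Hurwitz's theorem and the covolume formula,
$$\Phi^\infty(il)=\lim_{Y\to\infty}\big(\mathrm{Cov}(l,Y,Y,Y)-\tfrac\pi2Y\big),$$
and the $l$-derivatives converge too. The shrinking truncation triangle has sides $O(e^{-Y})$, so its angles sum to $\pi-O(e^{-2Y})$. The limit is therefore $\mathrm{Vol}(\Delta^\infty)$ plus half the sum of angle times length over the three base edges. This proves (ii). ∎

## 6. Proof of the Theorem

From now on, $e$ ranges over the non-inner edges, so that
$$Z=\sum_x\prod_e\sin x_e\prod_pW_p(x_p).$$

### Constants

For a small real vector $l$, let $\mathrm{Aff}_p$ be the tangent affine function of $y\mapsto\Phi_p(iy)$ at $y=l$. Since $\Phi_p(iy)$ is real, the $x$-gradient of $\operatorname{Re}\Phi_p(x+iy)$ vanishes at $x=0$. Since $\Phi_p$ is even, $y_j^{-1}\partial_{y_j}\Phi_p(iy)$ is continuous. Below, $|\cdot|$ is the Euclidean norm.

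By Proposition 3(b), there is an absolute $\rho>0$ with the following property. For an ordinary tetrahedron, when all coordinates of $x,y,l$ are at most $2\rho$ in size, Proposition 5 applies and
$$y_j^{-1}\partial_{y_j}\Phi(iy)\ge\tfrac14,\qquad\operatorname{Re}\Phi(x+iy)\le\mathrm{Aff}_p(y)-\tfrac15|x|^2+\tfrac13|y-l|^2.\tag{11}$$
There are finitely many types of block. So there are $\rho'\le\rho$ and $B$, depending only on $K$, such that for coordinates at most $2\rho'$ Proposition 5 applies to every block and
$$|y_j^{-1}\partial_{y_j}\Phi_p(iy)|\le B,\qquad\operatorname{Re}\Phi_p(x+iy)\le\mathrm{Aff}_p(y)+B|x|^2+B|y-l|^2.\tag{12}$$

Write $W_p=W_p^0+W_p^1$. Here $W_p^0=F_p$ on the cube $\max|x_j|\le\rho$ (for a block, $\le\rho'$), and $W_p^0=0$ elsewhere.

For an ordinary tetrahedron, Proposition 5(i) and Lemma 4 bound the exponent of $W_p^1$ by $v_8-2\delta$ everywhere, for an absolute $\delta\in(0,1)$. Put $c_0=\delta/6\pi^2$. Since $|x|^2\le6\pi^2$, the exponent of $W^1_p$ at every colouring is at most
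$$\Phi(0)-\delta-c_0|x|^2.\tag{13}$$
For a block, $W_p$ has bounded exponent. After enlarging $B$, there is $\delta'>0$, depending only on $K$, such that the exponent of $W_p^1$ at every colouring is at most
$$\Phi_p(0)-\delta'+B|x|^2.\tag{14}$$

Choose
$$N>\max\Big(3,\frac{384\pi^2}\delta,\frac{32\pi}{\rho\sqrt{c_0}}\Big),\qquad N'>\max\Big(N,\frac{320\pi^2K}{\delta'},\frac{32\pi}{\rho'\sqrt{c_0}},\frac{2B}{c_0}\Big).$$
Put $\rho_e=\rho$ if $s_e=0$, and $\rho_e=\rho'$ otherwise. The hypotheses of the Theorem give
$$Bs_e\le\tfrac{c_0}2n_e\le\tfrac1{10}n_e,\qquad n_e\rho_e\ge32\pi/\sqrt{c_0}.\tag{15}$$

### The hyperbolic structure

On the box $\prod_e[0,8\pi/n_e]$, define
$$G(y)=\sum_p\Phi_p(iy_p)-\pi\sum_ey_e.$$
By (11), (12) and (15), $\partial_eG=y_em_e(y)-\pi$, where $m_e$ is continuous and $m_e\ge n_e/8$. Apply Brouwer's theorem to the map $y\mapsto(\pi/m_e(y))_e$. We obtain a critical point $l$ of $G$ with
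$$0<l_e\le8\pi/n_e.\tag{16}$$

Give the pieces the shapes of Proposition 5(ii). Their faces match, because a right-angled hexagon is determined by three alternate sides. The equation $\partial_eG(l)=0$ says that the angle at $e$ is $2\pi$. So $M$ is hyperbolic as claimed, and $G(l)=\mathrm{Vol}(M)$.

Take all tangent functions at this $l$. Since $l$ is critical,
$$\sum_p\mathrm{Aff}_p(y_p)-\pi\sum_ey_e=\mathrm{Vol}(M)\qquad\text{for every }y.\tag{17}$$

### Expansion in the errors

Expand $Z=\sum_SZ_S$ over all sets $S$ of pieces. The term $Z_S$ uses $W_p^1$ for $p\in S$ and $W_p^0$ for $p\notin S$. Call an edge *frozen* if it meets a piece of $S$, and *free* otherwise.

Fix the colours of the frozen edges. Each free variable ranges over $\mathcal X\cap[-\rho_e,\rho_e]$. Apart from the factor $\sin x_e$, it enters only through the even holomorphic functions $F_p$. So we may apply (8) to *every* free edge, using the rectangle $|\operatorname{Re}z_e|\le\rho_e$, $|\operatorname{Im}z_e|\le l_e$.

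Write $z_e=x_e+iy_e$, with $y_e=0$ on frozen edges. Bound the pieces outside $S$ by (11) and (12). Bound the pieces in $S$ by (13) and (14), and then bound $\Phi_p(0)$ by (11) or (12) at $x=y=0$. Add these bounds and use (15) and (17). The integrand has exponent at most
$$\mathrm{Vol}(M)-\delta S_1-\delta'S_2+\sum_en_e\Big((y_e-l_e)^2-\frac{c_0}2x_e^2\Big),\tag{18}$$
where $S$ contains $S_1$ ordinary tetrahedra and $S_2$ blocks.

On the contour of a free edge, (15) and (16) give
$$|y_e-l_e|\le\frac{2l_e}{\rho_e}|x_e|\le\frac{\sqrt{c_0}}2|x_e|.$$
So a free edge contributes at most $-\frac{c_0}4n_ex_e^2$ to (18). A frozen edge contributes at most $n_el_e^2\le64\pi^2/n_e$.

An ordinary tetrahedron freezes at most $6$ edges. A block freezes at most $5K$ edges, each with $n_e\ge N'$. The number of frozen colourings is polynomial in $r$. Hence $Z_S$ has exponent at most
$$\mathrm{Vol}(M)-\Big(\delta-\frac{384\pi^2}N\Big)S_1-\Big(\delta'-\frac{320\pi^2K}{N'}\Big)S_2.$$
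This is strictly less than $\mathrm{Vol}(M)$ whenever $S\ne\emptyset$.

### The main term

In $Z_\emptyset$ all edges are free, and (18) is at most $\mathrm{Vol}(M)-\frac{c_0}4\sum n_ex_e^2$. So only the product of the top sides matters. There $1/\cos\pi\lambda z_e\approx2e^{i\pi\lambda z_e}$, and the phase is
$$\sum_p\Phi_p(z_p)+i\pi\sum_ez_e.$$
The point $z=il$ is critical, with value $\mathrm{Vol}(M)$. It is the unique maximum of the real part, and it is nondegenerate. The amplitude there is a nonzero multiple of $\prod_e\sinh l_e\prod_pA_p(il_p)$, which does not vanish.

By Laplace's method,
$$Z=C_1\prod_p\Theta_p\prod_e(\varepsilon\lambda^{1/2})\;e^{\lambda\mathrm{Vol}(M)}(1+o(1)),\qquad C_1\ne0.$$
The two products multiply to $\varepsilon^{\mathbf e}\lambda^{(\mathbf t+\mathbf e+\mathbf c)/2}$. Substituting in (6) and using $\chi(M)=\mathbf e-\mathbf t$ proves the Theorem. ∎

## 7. Proofs of the corollaries

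**Corollary A.** Take no blocks. Lifting a triangulation to a finite cover preserves valences. For the double, use the identity [Y, Theorem 1.2]
$$\mathrm{TV}_r(M)=2^b(\langle1\rangle/\sqrt r)^{-\chi(M)}\,\mathrm{RT}_r(DM).\qquad∎$$

**Corollary B.** In the model of [PR], the dual graph is a uniformly random simple 4-regular graph on $n$ vertices. We use the following standard facts [W], for a fixed $\ell$. The expected number of cycles of length at most $\ell$ is bounded. With probability tending to 1, the graph is connected and every connected subgraph on at most $2\ell$ vertices contains at most one cycle.

An edge of $\mathcal T$ of valence $k$ traces a closed non-backtracking walk of length $k$ in the dual graph. Its slots are the turns of this walk, and each turn is used once. So, with probability tending to 1, the edges of valence at most $\ell$ trace pairwise disjoint embedded cycles. These have length at least $3$, because the graph is simple.

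Take $K=N$, and let $\beta>0$. Choose $D\ge1$ so that, with probability at least $1-\beta$, there are at most $D$ cycles of length at most $N$. Put $\ell=5ND(N'+1)$. As blocks, take the bipyramids around the edges of valence at most $N$.

A non-inner edge with $s_e=0$ has $n_e>N$. A non-inner edge with $s_e>0$ has valence greater than $\ell$, by disjointness, and has $s_e\le5ND$. Hence $n_e\ge N's_e\ge N$.

So the Theorem applies with probability at least $1-\beta-o(1)$, and $\beta$ is arbitrary. ∎

**Corollary C.** By [FMP, Proposition 2.2] (see also [EFM, Proposition 2.1]), the minimal triangulation of $M\in\mathcal M_{g,k}$ consists of $k$ cusp blocks and $g-k$ further tetrahedra. It has a single non-inner edge, for which $n_e=6(g-k)$ and $s_e=6k$. Apply the Theorem with $K=3$, and take $N''=N'+1$. ∎

## References

- [BDKY] G. Belletti, R. Detcherry, E. Kalfagianni, T. Yang, *Growth of quantum 6j-symbols and applications to the volume conjecture*, arXiv:1807.03327.
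- [BY] G. Belletti, T. Yang, *Discrete Fourier transforms, quantum 6j-symbols and deeply truncated tetrahedra*, preprint, 2020.
- [CM] Q. Chen, J. Murakami, *Asymptotics of quantum 6j symbols*, J. Differential Geom. 123 (2023).
- [CY] Q. Chen, T. Yang, *Volume conjectures for the Reshetikhin–Turaev and the Turaev–Viro invariants*, Quantum Topol. 9 (2018); arXiv:1503.02547.
- [DKY] R. Detcherry, E. Kalfagianni, T. Yang, *Turaev–Viro invariants, colored Jones polynomials, and volume*, Quantum Topol. 9 (2018).
- [EFM] A. Ekanayake, M. Forester, N. Miller, *Minimal complexity cusped hyperbolic 3-manifolds with geodesic boundary*, arXiv:2508.18524.
- [FMP] R. Frigerio, B. Martelli, C. Petronio, *Dehn filling of cusped hyperbolic 3-manifolds with geodesic boundary*, J. Differential Geom. 64 (2003).
- [GR] G. Gasper, M. Rahman, *Basic Hypergeometric Series*, 2nd ed., Cambridge Univ. Press, 2004.
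- [MWWY] Y. Meng, B. Wu, T. Yang, Y. Yang, *On the volume conjectures for Dehn-filled 3-manifolds along fundamental shadow link complements with big volume*, arXiv:2611.08517.
- [MWY] Y. Meng, B. Wu, Y. Yang, *On the Chen–Yang volume conjecture for one-edge 3-manifolds with geodesic boundary*, arXiv:2611.39989.
- [PR] B. Petri, J. Raimbault, *A model for random three-manifolds*, arXiv:2009.11923.
- [R] S. Ruijsenaars, *First order analytic difference equations and integrable quantum systems*, J. Math. Phys. 38 (1997).
- [S] C. Shen, *The Chen–Yang volume conjecture for long integral fillings of fundamental shadow links*, arXiv:2609.11839.
- [W] N. Wormald, *Models of random regular graphs*, in Surveys in Combinatorics 1999, Cambridge Univ. Press.
- [Y] T. Yang, *A relative version of the Turaev–Viro invariants and the volume of hyperbolic polyhedral 3-manifolds*, arXiv:2009.04813.
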